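\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\Del}{\Delta}
\newcommand{\vp}{\varphi}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title[Integer valued random surfaces]{Fisher--Hartwig asymptotics for integer valued random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

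\begin{abstract}
We study integer valued fields $h$ on $\Z^2$ with action $\beta V(\na h)$, where $V$ is uniformly convex, at high temperature and at any slope. We prove that the generating function of the centered increment $h(0)-h(x)$ equals $|x|^{g\mu^2}(c(\mu)+O(|x|^{-\alpha}))$, with $|x|$ a Euclidean norm, for every complex $\mu$ with $|\operatorname{Im}\mu|<\pi$. This strip cannot be enlarged. As a consequence the cumulants of order at least three have finite limits, and a local limit theorem holds for increments as large as $\log|x|$. The proof shows that Gaussian smoothing restores the convexity of the action at every scale. It uses the Helffer--Sj\"ostrand formula, integration by parts in nested annuli and an $L^p$ estimate, and needs no cluster expansion.
\end{abstract}

\maketitle

\section{Introduction.}

Let $V:\R^2\to\R$ be a $C^3$ function with bounded third derivatives which satisfies
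\be\label{ell}
\la I\le V''(z)\le\La I,\qquad z\in\R^2,
\ee
for some $0<\la\le\La$. We assume no symmetry of $V$ and nothing about the ratio $\la/\La$. Write $\na_ih(x)=h(x+{\bf e}_i)-h(x)$, let $\na^*$ be the adjoint of $\na$, and put $\Del=\na^*\na\ge0$.

Given an integer $N$ and a slope $\om_N\in N^{-1}\Z^2$, consider the functions $h:\Z^2\to\Z$ with $h(0)=0$ for which $h(x)-\om_N\cdot x$ is well defined on the torus $Q=(\Z/N\Z)^2$. We give them the probabilities
\be\label{PN}
P_N(h)=\exp\Big[-\beta\sum_{x\in Q}V(\na h(x))\Big]\Big/{\rm normalization}.
\ee
Let $P$ be any weak limit of these measures along a sequence with $N\to\infty$ and $\om_N\to\om\in\R^2$. For small $\beta$ such limits exist, by (\ref{subg}) below. Expectations are denoted by $\langle\cdot\rangle_N$ and $\langle\cdot\rangle$. Our subject is the centered increment
\[
Y_x=h(0)-h(x)+\om\cdot x .
\]

When the heights are real and $\la/\La>1/2$, Conlon and Spencer \cite{cs} proved that the third derivative of $\log\langle e^{\mu Y_x}\rangle$ is bounded uniformly in $x$ and in real $\mu$. They were motivated by exactly solvable models with integer heights, where the interesting values of $\mu$ are imaginary. They observed that their method does not reach such models, because the integer constraint destroys convexity. We treat integer heights and complex $\mu$.

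\begin{theorem}\label{main}
There is $\beta_0>0$, depending only on $\la,\La$, such that the following holds for $0<\beta\le\beta_0$ and every $P$ as above. There are a symmetric matrix $a$ with $\la/3\le a\le3\La$ and a function $c$, holomorphic in the strip $|\operatorname{Im}\mu|<\pi$ and positive on $\R$, such that
\be\label{FH}
\langle e^{\mu Y_x}\rangle=|x|_a^{\,g\mu^2}\big(c(\mu)+O(|x|^{-\alpha})\big),\qquad g=\frac1{2\pi\beta\sqrt{\det a}},\quad |x|_a^2=x\cdot a^{-1}x .
\ee
The estimate is uniform on each compact subset of the strip, with an exponent $\alpha>0$ which may depend on the subset.
\end{theorem}

\noindent\textbf{Remark:} The modulus of $\langle e^{\mu Y_x}\rangle$ has period $2\pi i$ in $\mu$. Hence (\ref{FH}) fails in every wider strip. Since $c(0)=1$, the zeros of $c$ are isolated. Away from them (\ref{FH}) gives the exact power law of the fractional charge correlation $\langle e^{iqY_x}\rangle$, $|q|<\pi$. We do not decide whether $c$ has zeros or whether $P$ is unique. Unlike the bound in \cite{cs}, our estimates are only locally uniform in real $\mu$.

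\smallskip
Theorem \ref{main} implies a strong central limit theorem and a local limit theorem.

\begin{theorem}\label{cor}
Under the same assumptions put $\sigma_x^2=2g\log|x|_a$. For $k\ge0$, and locally uniformly in $\mu\in\R$, there is $\alpha>0$ such that
\be\label{cum}
\frac{\pa^k}{\pa\mu^k}\Big[\log\langle e^{\mu Y_x}\rangle-\frac{\sigma_x^2\mu^2}2-\log c(\mu)\Big]=O(|x|^{-\alpha}).
\ee
In particular each cumulant of $Y_x$ of order at least three converges as $|x|\to\infty$. Moreover, for each $D$ and uniformly in $y\in\Z+\om\cdot x$ with $|y|\le D\log|x|$,
\be\label{llt}
P(Y_x=y)=\frac{c(y/\sigma_x^2)}{\sqrt{2\pi}\,\sigma_x}\,e^{-y^2/2\sigma_x^2}\Big(1+O\Big(\frac1{\log|x|}\Big)\Big).
\ee
\end{theorem}

\noindent\textbf{Relation to earlier work:} Formulas such as (\ref{FH}) are classical for determinantal models. For Toeplitz determinants they are the Fisher--Hartwig asymptotics \cite{dik}. For dimer heights see Pinson \cite{pinson} and Dub\'edat \cite{dubedat}, and for weakly interacting dimers the cumulant bounds in \cite{gmt}.

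Without an exact solution much less is known. Fr\"ohlich and Spencer \cite{fs} proved that the discrete Gaussian and solid-on-solid models are rough at high temperature, and obtained power law bounds with unequal exponents. Lammers \cite{lammers} proved delocalization for general convex potentials on cubic planar graphs. For the discrete Gaussian model, where $V$ is quadratic, Bauerschmidt, Park and Rodriguez \cite{bpr} proved convergence to the free field at high temperature. The result closest to ours is due to Park \cite{park}, who obtained the asymptotics of the generating function in that model for sufficiently small complex $\mu$. Fractional charge correlations were also computed by Falco \cite{falco} for a Coulomb gas of small activity on its transition line, and by Biskup and Huang \cite{bh} for hierarchical models. These works use renormalization around a Gaussian measure. Free field limits have recently been proved for other integer valued surfaces \cite{ll,oai}. Such limits concern macroscopic averages and do not determine the behavior of $\langle e^{\mu Y_x}\rangle$. For real valued fields we mention the scaling limit of Naddaf and Spencer \cite{ns} and the local limit theorem of Wu \cite{wu}. Our measures are not small perturbations of Gaussian measures, however small $\beta$ is. As far as we know, the full strip is new even for quadratic $V$.

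\medskip
\noindent\textbf{Idea of Proof:} Rescale the heights to have spacing $\ve=\sqrt\beta$, and add white noise of amplitude $\ell$. The resulting real valued field has an action $U_\ell$, which evolves in $\ell$ by the Polchinski flow (see \cite{bbd}). Adding a constant to the field changes $U_\ell$ periodically, with period $\ve$. We show that the oscillating part of $U_\ell$ is of order $\ell^{-A}$ with $A$ large, and that the remaining part is convex, with ellipticity constants independent of $\ell$. The proof is an induction from scale $\ell$ to scale $\ell^{5/4}$. Such rapidly growing scales go back to \cite{fs}, and they allow us to lose powers of $\ell$ at each step. The losses are recovered by integrating by parts in about $\log\ell$ nested annuli, each of which gains a factor $C\ve$. This is an argument of Mermin--Wagner type; compare \cite{wu}.

Once convexity is restored, the Helffer--Sj\"ostrand formula \cite{hs,ns} and an estimate of Meyers type show that $U_\ell$ is nearly quadratic on typical fields. This takes the place of the third moment bound in \cite{cs}; see \cite{ad} for the use of Meyers estimates for real valued fields. It gives (\ref{FH}) for real $\mu$. It also gives an upper bound of McBryan--Spencer type \cite{ms} with the sharp exponent throughout the strip. Analytic interpolation between these two statements proves the theorem.

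The induction is carried out in \S2 and the Meyers estimate is proved in \S3. Real exponents are treated in \S4 and complex exponents in \S5.

\section{The Effective Action}

The goal of this section is to control $U_\ell$ at all scales, uniformly in the field. Here $C,c$ denote positive constants depending only on $\la,\La$. We fix $A=10^4$, then choose $\ell_0$ large, and finally choose $\ve$ small.

On $Q$ we write $|x-y|$ for the distance in the maximum norm and $B_r(x)$ for the corresponding ball, with $B_r=B_r(0)$. The $\ell^2$ inner product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. For a function of a field $\vp\in\R^Q$, $\pa_x$ is the derivative in $\vp(x)$, and $\pa_b=\sum_xb(x)\pa_x$. The constant field is $\one$.

Put $\ve=\sqrt\beta$ and $\phi(x)=\ve(h(x)-\om_N\cdot x)$. Let $\mathcal L$ be the set of all $\phi\in\R^Q$ with $\phi(x)\in\ve(\Z-\om_N\cdot x)$. Then (\ref{PN}) is the measure with weight $e^{-H}$ on $\mathcal L$ modulo $\ve\Z\one$, where $H(\phi)=\sum_xV_\ve(\na\phi(x))$. The function $V_\ve(z)=\beta V(\om_N+z/\ve)$ again satisfies (\ref{ell}). Define
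\[
W_\ell(f)=\log\sum_{\phi\in\mathcal L}\exp\Big[-H(\phi)-\frac{\|\phi\|^2}{2\ell^2}+(f,\phi)\Big],\qquad
U_\ell(\vp)=\frac{\|\vp\|^2}{2\ell^2}-W_\ell(\ell^{-2}\vp).
\]
The probability measure $P_{\ell,f}$ with the weights in this sum has mean $W_\ell'(f)$ and covariance
\be\label{CU}
C_\ell(f)=W''_\ell(f)=\ell^2-\ell^4U_\ell''(\ell^2f).
\ee
Let $\zeta$ be an independent standard Gaussian vector in $\R^Q$. Under $P_N$ the field $\vp=\phi+\ell\zeta$, taken modulo $\ve\Z\one$, has density proportional to $e^{-U_\ell}$. Given $\vp$, the law of $\phi$ is $P_{\ell,\ell^{-2}\vp}$. We have $U_\ell(\vp+\ve\one)=U_\ell(\vp)$, and we decompose
\[
U_\ell=\bar U_\ell+\tilde U_\ell,\qquad \bar U_\ell(\vp)=\frac1\ve\int_0^\ve U_\ell(\vp+s\one)\,ds .
\]
The function $\bar U_\ell$ is invariant under the addition of constants. It is also translation invariant, since a translation shifts $\mathcal L$ by a constant.

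For a function $U$ on $\R^Q$ and $t>0$ let
\[
\F_tU(\vp')=-\log\int e^{-\Phi(\vp)}d\vp,\qquad \Phi(\vp)=U(\vp)+\frac{\|\vp-\vp'\|^2}{2t}.
\]
Up to an additive constant, $U_{\ell'}=\F_tU_\ell$ when $\ell'^2=\ell^2+t$. In this section $\E$ and $\Cov$ refer to the probability density proportional to $e^{-\Phi}$. Then
\be\label{flow}
\pa_x\F_tU=\E\,\pa_xU,\qquad(\F_tU)''=t^{-1}-t^{-2}\Cov(\vp,\vp).
\ee
Put $S_\ell(\la)=\la\Del(1+\ell^2\la\Del)^{-1}$. The Brascamp--Lieb inequality \cite{bl} and the Cram\'er--Rao inequality $\Cov(\vp,\vp)\ge(\E\Phi'')^{-1}$ give, for $\ell\ge0$ and $\ell'^2=\ell^2+t$,
\be\label{BL}
S_\ell(\la')\le U''\le S_\ell(\La')\quad\Longrightarrow\quad S_{\ell'}(\la')\le(\F_tU)''\le S_{\ell'}(\La').
\ee
We measure the decay of a matrix $S$ by $\|S\|_{[\xi]}=\sup_\gamma\|e^{\gamma/\xi}Se^{-\gamma/\xi}\|$, where $\gamma$ runs over the $1$-Lipschitz functions on $Q$. Thus $|S(x,y)|\le\|S\|_{[\xi]}e^{-|x-y|/\xi}$. Put $\xi_\ell=\ell(\log\ell)^9$.

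\begin{proposition}\label{RG}
For $\ell_0\le\ell\le\sqrt N$ and all $\vp$,
\begin{gather}
\|U_\ell''\|_{[\xi_\ell]}\le4\ell^{-2},\label{P1}\\
|\pa_x\tilde U_\ell|\le\ell^{-A},\qquad|\pa_x\pa_y\tilde U_\ell|\le\ell^{-A},\label{P2}\\
S_\ell(\la/2)\le\bar U_\ell''\le S_\ell(2\La).\label{P3}
\end{gather}
Let $\ell_j=\ell_{j-1}^{5/4}$, $t_j=\ell_j^2-\ell_{j-1}^2$ and $t_0=\ell_0^2$. Define $E_0=\bar U_{\ell_0}-\F_{t_0}H$ and $E_j=\bar U_{\ell_j}-\F_{t_j}\bar U_{\ell_{j-1}}$. These functions are invariant under the addition of constants. For $\ell_j\le\sqrt N$, with $\xi=\xi_{\ell_j}$,
\be\label{Ej}
|\pa_x\pa_yE_j|\le\ell_j^{-A/4}e^{-|x-y|/2\xi},\qquad|\pa_x\pa_y\pa_zE_j|\le C\ell_j^{-A/8}e^{-(|x-y|+|x-z|)/8\xi}.
\ee
\end{proposition}

We shall use the Landau--Kolmogorov inequality for functions on $\R$,
\be\label{LK}
\sup|u'|\le C_k(\sup|u|)^{1-1/k}(\sup|u^{(k)}|)^{1/k}.
\ee
To sum a kernel which is both small and exponentially decaying, we always use the smallness up to a distance of order $\xi\log\ell$ and the decay beyond it. For example, (\ref{P1}) and (\ref{P2}) give
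\be\label{rows}
\sum_y|\pa_x\pa_y\tilde U_\ell|\le\ell^{3-A}.
\ee

\begin{lem}\label{HS}
Let $t\ge1$, $Bt\ge1$ and $\xi'=3\xi\sqrt{Bt}$. Suppose that $U$ is smooth, and that $\|U''\|_{[\xi]}\le B$ and $U''\ge-1/4t$ everywhere. Then $\|(\F_tU)''\|_{[\xi']}\le3/t$, and
\be\label{cov}
|\Cov(F,G)|\le2t\sum_{x,y}e^{-|x-y|/\xi'}(\E|\pa_xF|^2)^{1/2}(\E|\pa_yG|^2)^{1/2}.
\ee
The partial derivatives of $\F_tU$ of orders two to five are bounded by $C$, and those of $\vp'\mapsto\E F$ of order at most four by $C\sup|F|$. If $U^1$ satisfies the same hypotheses and $|\pa_x(U^1-U)|\le\del$ for all $x$, then the first and second partial derivatives of $\F_tU^1-\F_tU$ are bounded by $C\del\xi'^2$.
\end{lem}

\begin{proof}
We use the method of Combes and Thomas. The matrix $T(z)=e^{z\gamma}U''e^{-z\gamma}$ is analytic, with norm at most $B$ for $|z|\le1/\xi$, and $T(-z)$ is its transpose. By Cauchy's estimates the symmetric part of $T(1/\xi')$ differs from $U''$ by at most $2B(\xi/\xi')^2\le1/4t$. So the symmetric part of $e^{\gamma/\xi'}\Phi''e^{-\gamma/\xi'}$ is at least $1/2t$. The Helffer--Sj\"ostrand formula reads
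\[
\Cov(F,G)=\E\big(dF,(d^*d+\Phi'')^{-1}dG\big),
\]
where $d^*d\ge0$ acts on the field variable and commutes with $e^{\gamma/\xi'}$. Therefore $e^{\gamma/\xi'}(d^*d+\Phi'')^{-1}e^{-\gamma/\xi'}$ has norm at most $2t$. This proves (\ref{cov}) and, by (\ref{flow}), the first assertion.

Differentiation in $\vp'(y)$ inserts $t^{-1}\vp(y)$ into a cumulant. By \cite{bl} the centered $k$th moment of $\vp(y)$ is at most $C_kt^{k/2}$. The bounds on derivatives follow. Finally, $\F_tU^1-\F_tU=\int_0^1\E_s(U^1-U)\,ds$, where $\E_s$ corresponds to $U+s(U^1-U)$. The first and second derivatives of the integrand are covariances of $U^1-U$ with $t^{-1}\vp(y)$ and with $t^{-2}(\vp(y)-\E_s\vp(y))(\vp(z)-\E_s\vp(z))$. Now apply (\ref{cov}).
\end{proof}

The next lemma compares integer and real heights at a microscopic scale.

\begin{lem}\label{base}
There is $\ell_*\in(0,1]$, depending only on $\La$, such that for $\ve\le\ell_*$ the functions $U=U_{\ell_*}$ and $U^c=\F_{\ell_*^2}H$ satisfy
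\[
|\pa_x(U-U^c)|\le C\ve,\quad|\pa_x\pa_y(U-U^c)|\le C\sqrt\ve,\quad|\pa_x\pa_yU|+|\pa_x\pa_yU^c|\le Ce^{-c|x-y|}.
\]
\end{lem}

\begin{proof}
Consider $P_{\ell_*,f}$ and its real valued analogue. For small $\ell_*$ the conditional law of one height has a potential with second derivative in $[\ell_*^{-2},2\ell_*^{-2}]$, and it lives on a translate of $\ve\Z$ or on $\R$. In both cases its variance is at most $C_0\ell_*^2$, with $C_0$ universal. Comparing Riemann sums with integrals shows that the two laws are within $C\ve$ in the Wasserstein distance $W_1$.

Changing a neighboring height by $s$ changes the derivative of the potential by at most $4\La|s|$. The covariance of two Lipschitz functions is bounded by the variance times their Lipschitz constants. So the conditional law moves by at most $4C_0\La\ell_*^2|s|$ in $W_1$. For small $\ell_*$, Dobrushin's comparison theorem in its Wasserstein form \cite{dob,follmer} therefore applies. It shows that the two means of $\phi(x)$ differ by at most $C\ve$. It also shows that the derivative of either mean in $f(y)$ is at most $Ce^{-c|x-y|}$. These are the first and third estimates.

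The variances are thus bounded for all $f$, so the $\phi(x)$ are uniformly sub-Gaussian. Hence the third derivatives of $U$ and $U^c$ are bounded, and (\ref{LK}) gives the second estimate.
\end{proof}

The smallness of $\ve$ enters the induction through the following lemma.

\begin{lem}\label{MW}
Suppose that (\ref{P1})--(\ref{P3}) hold at scale $\ell\ge\ell_0$, and that $\ell'=\ell^{5/4}\le\sqrt N$. Take $U=U_\ell$, $t=\ell'^2-\ell^2$ and $\del=\ell^{-A}$. Then $|\E\,\pa_x\tilde U_\ell|\le\del^2\ell^7$ for all $x$ and $\vp'$.
\end{lem}

\begin{proof}
For a function $F$ such that $s\mapsto F(\vp+s\one)$ has period $\ve$ and mean zero, put
\[
IF(\vp)=\int_0^\ve\Big(\frac s\ve-\frac12\Big)F(\vp+s\one)\,ds .
\]
Then $IF$ has the same property, $\pa_\one IF=F$, and $\sup|IF|\le\ve\sup|F|$. Let $F_j=I^j\pa_x\tilde U_\ell$. We have $|F_j|\le\ve^j\del$ and $|\pa_yF_j|\le\ve^je^{-|x-y|/\xi_\ell}$.

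Let $k=\lceil(\log\ell)/20\rceil$ and $R_i=8^{i-1}\ell^{9/8}$ for $1\le i\le k$, so that $R_k\le\ell'$. Choose $b_i$ equal to $1$ on $B_{R_i}(x)$ and supported in $B_{4R_i}(x)$, with $|b_i|+R_i|\na b_i|\le C$ and $\sum_yb_i(y)=0$. Put $X_i=\pa_{b_i}\Phi$.

For any $b$, Taylor's formula for $\Phi(\vp-b)$ gives $\E e^{\pa_b\Phi}\le\exp(\frac12\sup(b,\Phi''b))$. By (\ref{P3}) and (\ref{rows}), $\Phi''\le2\La\Del+C\ell'^{-2}$. The $\na b_i$ have disjoint supports, so $(b,\Phi''b)\le C|J|$ when $b=\sum_{i\in J}\pm b_i$. Since $|X_i|\le e^{X_i}+e^{-X_i}$, it follows that
\be\label{prodX}
\E\prod_{i\in J}|X_i|\le C^{|J|},\qquad J\subset\{1,\dots,k\}.
\ee
For $i<j$ we have $(b_i,b_j)=\sum_yb_i(y)=0$. Using $\bar U_\ell''\one=0$, (\ref{rows}) and (\ref{P1}), we obtain
\[
|\pa_{b_j}X_i|=\big|(b_i,\tilde U_\ell''\one)-(b_i,U_\ell''(\one-b_j))\big|\le\del\ell^6 .
\]
Also $|F_{j-1}-\pa_{b_j}F_j|=|\pa_{\one-b_j}F_j|\le\ve^j\del^2$, because $R_1/\xi_\ell\ge\ell^{1/9}$. Put $M_j=\E[F_jX_1\cdots X_j]$. In $M_{j-1}$ replace $F_{j-1}$ by $\pa_{b_j}F_j$ and integrate by parts. By (\ref{prodX}) this gives $|M_{j-1}-M_j|\le j(C\ve)^j\del^2\ell^6$. Finally $|M_k|\le(C\ve)^k\del\le\del^2$ if $C\ve\le e^{-20A}$. Summing over $j$ proves the lemma.
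\end{proof}

\begin{proof}[Proof of Proposition \ref{RG}]
We prove (\ref{P3}) with the better constants $\la_\ell=\la(\frac12+\ell^{-1})$ and $\La_\ell=\La(2-\ell^{-1})$. Two observations will be used. A symmetric matrix $e$ with $e\one=0$ satisfies
\be\label{grad}
(u,ew)=-\frac12\sum_{x,y}e(x,x+y)[u(x+y)-u(x)][w(x+y)-w(x)],
\ee
so that $\pm e\le C\sum_y|y|^2\sup_x|e(x,x+y)|\,\Del$. Secondly, $dS_\ell(\la')/d\la'\ge c\ell^{-4}\Del$ for $\la'\le2\La$.

First let $\ell_0\le\ell\le\ell_0^{5/4}$. By Lemma \ref{base} and the convexity of $U^c$, both $U_{\ell_*}$ and $U^c$ satisfy the hypotheses of Lemma \ref{HS} with $t=\ell^2-\ell_*^2$ and $B,\xi\le C$, provided $\ve$ is small. Here $\xi'\le C\ell\le\xi_\ell$, which gives (\ref{P1}). The first and second derivatives of $U_\ell-\F_{\ell^2}H$ are at most $C\ve\ell^2$. The function $\F_{\ell^2}H$ is invariant under the addition of constants, and by (\ref{BL}) its Hessian lies between $S_\ell(\la)$ and $S_\ell(\La)$. For small $\ve$ we obtain (\ref{P2}) and, by the two observations, (\ref{P3}).

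Now assume the estimates at scale $\ell$, and let $\ell',t,\del$ be as in Lemma \ref{MW}. Lemma \ref{HS} applies to $U_\ell$ and to $\bar U_\ell$, with $B=4\ell^{-2}$ and $\xi'\le6\xi_\ell\ell'/\ell\le\xi_{\ell'}$. This gives (\ref{P1}) at scale $\ell'$.

The function $E=\bar U_{\ell'}-\F_t\bar U_\ell$ is, up to a constant, the average of $\F_tU_\ell-\F_t\bar U_\ell$ over constant shifts. By Lemma \ref{HS},
\be\label{Ebd}
|\pa_x\pa_yE|\le\min\big(C\del\xi_{\ell'}^2,\ e^{-|x-y|/\xi_{\ell'}}\big).
\ee
Hence $\pm E''\le\del\ell^9\Del$. Since $\del\ell^9\ell'^4$ is much smaller than $\la_\ell-\la_{\ell'}$ and $\La_{\ell'}-\La_\ell$, the bound (\ref{P3}) at scale $\ell'$ follows from (\ref{BL}).

To prove (\ref{P2}), put $\Theta_x(\vp')=\E\,\pa_x\tilde U_\ell$. By (\ref{flow}) we have $\pa_\one U_{\ell'}=\sum_x\Theta_x$, and so $\pa_y\tilde U_{\ell'}=I\sum_x\pa_y\Theta_x$. Lemmas \ref{MW} and \ref{HS} give $|\Theta_x|\le\del^2\ell^7$ and $|\pa_y^4\Theta_x|\le C\del$. Thus $|\pa_y\Theta_x|\le C\del^{7/4}\ell^{21/4}$ by (\ref{LK}). On the other hand (\ref{cov}) gives $|\pa_y\Theta_x|\le C\xi_\ell^2e^{-|x-y|/\xi_{\ell'}}$. Summing over $x$, we get $|\pa_y\tilde U_{\ell'}|\le\del^{7/4}\ell^8$. Another application of (\ref{LK}) with $k=4$ gives $|\pa_z\pa_y\tilde U_{\ell'}|\le C\del^{21/16}\ell^6$. Both bounds are smaller than $\del^{5/4}=\ell'^{-A}$. This completes the induction.

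The first bound in (\ref{Ej}) is the geometric mean of the two bounds in (\ref{Ebd}), or of their analogues in the initial step. The second follows from the first by (\ref{LK}) with $k=2$ and the symmetry in $x,y,z$.
\end{proof}

We record some consequences. Put $G=(\Del+\ell^{-2})^{-1}$. By (\ref{CU}) and the proposition, for all $f$,
\be\label{Cbd}
C_\ell(f)\le CG,\qquad|C_\ell(f)(x,y)|\le5\ell^2e^{-|x-y|/\xi_\ell}.
\ee
Next take $\ell=\sqrt N$. Then $|\tilde U_\ell|=|I\sum_x\pa_x\tilde U_\ell|\le N^2\ell^{-A}$. Under the density $e^{-\bar U_\ell}$ the gradient of $\vp$ has mean zero, and the Brascamp--Lieb inequality applies with $S_\ell(\la/2)^{-1}=2\la^{-1}\Del^{-1}+\ell^2$. Dividing by the generating function of the noise, we find
\be\label{subg}
0\le\Gamma(v):=\log\langle e^{(v,\phi)}\rangle_N\le\la^{-1}(v,\Del^{-1}v)+N^{-1}\qquad\text{if }(v,\one)=0 .
\ee
The lower bound is Jensen's inequality. In particular the $P_N$ are tight, and exponential moments converge along the sequence defining $P$.

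\section{The $L^p$ Theory}

We now show that $C_\ell(f)$ depends weakly on $f$ when it is tested against a function which is spread out. From here on $\ve$ is fixed, $\ell\le\sqrt N$ is large, and constants may depend on $V$ and $\ve$ but not on $\ell$ or $N$. Define
\[
\N_r(f)=\inf\{\|F\|_r+\ell\|f_0\|_r:\ f=\na^*F+f_0\}.
\]
Clearly $\|f\|_r\le C\N_r(f)$ and $|(f,w)|\le\N_2(f)(\|\na w\|+\ell^{-1}\|w\|)$. The choice $F=\na Gf$, $f_0=\ell^{-2}Gf$ and Young's inequality give
\be\label{young}
\N_2(f)^2\le2(f,Gf),\qquad\N_r(f)\le C\ell^{2/r}\|f\|\quad(2\le r<\infty).
\ee

\begin{proposition}\label{holder}
There is $p\in(2,3)$ such that, with $\nu=1-2/p$ and for all $u,v,f,f'$,
\be\label{H}
|(v,[C_\ell(f)-C_\ell(f')]u)|\le C\N_2(v)\N_p(u)\N_2(f-f')^\nu+\ell^{-100}\|v\|\|u\| .
\ee
\end{proposition}

\begin{proof}
\emph{Step 1: a convex model.} Choose $J$ with $\ell^{1/5}\le\ell_J\le\ell^{1/4}$, and put $t=\ell^2-\ell_J^2$. By Lemma \ref{HS}, the Hessians of $U_\ell$ and $\F_t\bar U_{\ell_J}$ differ in norm by at most $\ell^{-110}$. By the definition of the $E_j$, the function $\exp[-\F_t\bar U_{\ell_J}(\vp)]$ is a constant times
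\[
\int\exp\Big[-H(\psi)-\sum_{j=0}^J\Big(\frac{\|\zeta_j\|^2}{2t_j}+E_j(\psi_j)\Big)-\frac{\|\psi_J-\vp\|^2}{2t}\Big]d\psi\,d\zeta_0\cdots d\zeta_J ,
\]
where $\psi_j=\psi+\zeta_0+\dots+\zeta_j$. In view of (\ref{CU}) and (\ref{flow}), it is enough to prove (\ref{H}), without its last term, for the covariance of $\psi_J$ under this measure, with $f=\vp/t$.

The action is uniformly convex in $(\psi,\zeta_0,\dots,\zeta_J)$. Indeed $\pm E_j''\le\ell_j^{-100}\Del$ by (\ref{Ej}) and (\ref{grad}), while $\|\na\psi_j\|^2\le2\|\na\psi\|^2+16\ell_j^2\sum_i\|\zeta_i\|^2/t_i$. So its Langevin equation has a unique stationary solution $\Psi^f$, defined for all times $\tau\in\R$. We drive all these solutions by the same Brownian motion. Differences of solutions, and their derivatives in $f$, solve linear systems
\be\label{lin}
\begin{aligned}
\pa_\tau w+\na^*{\bf a}\na w+\textstyle\sum_{k\ge0}e_kw_k+t^{-1}w_J&=\sigma,\\
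\pa_\tau z_j+t_j^{-1}z_j+\textstyle\sum_{k\ge j}e_kw_k+t^{-1}w_J&=\sigma_j,\qquad0\le j\le J.
\end{aligned}
\ee
Here $w_k=w+z_0+\dots+z_k$, and ${\bf a}$, $e_k$ are values or averages of $V_\ve''$, $E_k''$. In the rest of the proof, norms include the expectation at a fixed time. All these norms are finite by convexity.

\emph{Step 2: the Meyers estimate.} There are $p\in(2,3)$ and $C$, depending only on $\la,\La$, such that stationary solutions of $\pa_\tau w+\na^*{\bf a}\na w+t^{-1}w=\sigma$ satisfy
\be\label{mey}
\|\na w\|_r+\ell^{-1}\|w\|_r\le C\N_r(\sigma),\qquad r\in\{2,p\}.
\ee
To see this, let $\mathcal R=(\pa_\tau+\La\Del+t^{-1})^{-1}$ and $T=\La\na\mathcal R\na^*$, acting on functions on $\R\times\Z^2$. The operator $T$ has $L^2$ norm at most $1$. It is a parabolic Calder\'on--Zygmund operator \cite{stein}, so its $L^4$ norm is bounded uniformly in $t$. By interpolation, $(1-\la/\La)\|T\|_p<1$ for $p$ close to $2$. The kernels of $\mathcal R$ and $\na\mathcal R$ have $L^1$ norms at most $t$ and $C\sqrt t$. All these are convolutions with integrable kernels, so the bounds transfer to stationary processes on $Q$ \cite{cw}. Write ${\bf a}=\La(1-{\bf b})$ and $\sigma=\na^*F+f_0$. Then
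\[
w=\mathcal R\na^*(\La{\bf b}\na w+F)+\mathcal Rf_0,\qquad0\le{\bf b}\le1-\la/\La .
\]
Taking the gradient and absorbing $T{\bf b}\na w$ gives (\ref{mey}).

\emph{Step 3: the system.} For a solution of (\ref{lin}) put
\[
\mathcal A=\|\na w\|_r+\ell^{-1}\|w\|_r,\qquad Z_j=\sum_{i\le j}\|z_i\|_r,\qquad\mathcal B=\max_j\ell_j^{-2}Z_j .
\]
By (\ref{grad}), a symmetric matrix $e$ with $e\one=0$ satisfies
\be\label{eN}
\N_r(ew)\le C\sum_y|y|\,\big\|e(\cdot,\cdot+y)[w(\cdot+y)-w]\big\|_r .
\ee
Hence $\N_r(e_kw_k)\le C\ell_k^{-100}(\mathcal A+\mathcal B)$ by (\ref{Ej}). Apply (\ref{mey}) to the first equation in (\ref{lin}), and integrate the others in time. Since $\sum_{i\le j}t_i=\ell_j^2\le\ell^{1/2}$, we obtain
\be\label{AZ}
\mathcal A\le C\N_r(\sigma)+\eta(\mathcal A+\mathcal B),\qquad Z_j\le\sum_{i\le j}t_i\|\sigma_i\|_r+\eta(\mathcal A+\mathcal B).
\ee
Here $\eta=C(\ell_0^{-90}+\ell^{-1/2})$ with $C$ depending only on $\la,\La$, so we may assume $\eta\le1/4$. It follows that
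\be\label{AB}
\mathcal A+\mathcal B\le C\big(\N_r(\sigma)+\max_i\|\sigma_i\|_r\big).
\ee

\emph{Step 4: comparison.} Let $(w,z)$ and $(w',z')$ be the derivatives of $\Psi^f$ and $\Psi^{f'}$ in the direction $u$. The expectations of $w_J$ and $w'_J$ are the two covariance matrices applied to $u$. Both solve (\ref{lin}) with all sources equal to $u$, the coefficients being $({\bf a},e_k)$ and $({\bf a}',e'_k)$. By (\ref{AB}),
\[
\|\na w'\|_p\le C\N_p(u),\qquad\|\na w'_k\|_p\le C\ell_k^2\N_p(u).
\]
Likewise $\Psi^f-\Psi^{f'}$ solves (\ref{lin}) with all sources equal to $f-f'$. Its components $D=\psi^f-\psi^{f'}$ and $D_k=\psi_k^f-\psi_k^{f'}$ therefore satisfy
\[
\|\na D\|_2\le C\N_2(f-f'),\qquad\|\na D_k\|_2\le C\ell_k^2\N_2(f-f').
\]
The difference $(w-w',z-z')$ solves (\ref{lin}) with
\[
\sigma_j=-\sum_{k\ge j}(e_k-e_k')w_k',\qquad\sigma=\sigma_0-\na^*({\bf a}-{\bf a}')\na w' .
\]
Put $\Xi=\N_p(u)\N_2(f-f')^\nu$. We have $|{\bf a}-{\bf a}'|\le C\min(1,|\na D|)\le C|\na D|^\nu$. H\"older's inequality then gives $\|({\bf a}-{\bf a}')\na w'\|_2\le C\Xi$. By (\ref{Ej}) and the invariance of $E_k$ under constant shifts, with $\xi=\xi_{\ell_k}$,
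\[
|(e_k-e'_k)(x,y)|\le C\ell_k^{-A/8}e^{-|x-y|/8\xi}\Big(\sum_ze^{-|x-z|/8\xi}|D_k(z)-D_k(x)|\Big)^{\nu}.
\]
Thus (\ref{eN}) and H\"older's inequality give $\N_2((e_k-e_k')w_k')\le C\ell_k^{-50}\Xi$. Now (\ref{AB}) and (\ref{AZ}), with $r=2$, show that $\mathcal A+Z_J\le C\Xi$ for the difference. Pairing $w_J-w'_J$ with $v$ finishes the proof.
\end{proof}

\section{Real Exponents}

In this section we prove Theorem \ref{main} for real $\mu$. We always take $N$ sufficiently large in terms of $\ell$. A quantity is \emph{negligible} if it is $O(\ell^{-D})$ for every $D$, uniformly in such $N$. An event is \emph{typical} if its complement has negligible probability. Write $W=W_\ell$, normalized by $W(0)=0$, and put $\theta=\nu/20$.

The matrix $\bar U_\ell''(0)$ is symmetric and translation invariant, and it annihilates constants. Let $K$ be obtained from it by deleting the entries at distance greater than $r_0=\xi_\ell\log^2\ell$ and adjusting the diagonal so that $K\one=0$. By (\ref{P1}) and (\ref{grad}), the change is bounded by a negligible multiple of $\Del$. The symbol $\hat K$ is an even trigonometric polynomial of degree at most $r_0$. By (\ref{P3}), for large $N$ it lies between the symbols of $S_\ell(\la/3)$ and $S_\ell(3\La)$ on all of $[-\pi,\pi]^2$. In particular $|\hat K|\le\ell^{-2}$. Bernstein's inequality then gives a matrix $a_\ell$, with $\la/3\le a_\ell\le3\La$, such that
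\be\label{symb}
|\hat K(k)-k\cdot a_\ell k|\le Cr_0^4\ell^{-2}|k|^4=C\ell^2(\log\ell)^{44}|k|^4 .
\ee
Put $\rho=1-\ell^2K$. Then $\rho\one=\one$ and
\be\label{rho}
0\le\hat\rho(k)\le(1+c\ell^2|k|^2)^{-1},\qquad\|C_\ell(0)-\ell^2\rho\|+\|W'(0)\|_\infty\le\ell^{-100}.
\ee
The second estimate uses (\ref{P2}) and the fact that the gradient of $\bar U_\ell$ vanishes at $0$, by its two invariances.

\begin{lem}\label{quad}
Fix $D$, and let $|x|\le\ell^D$ and $R=\ell^{1+\theta}$. Let $\mathcal V$ be the set of functions $v$ supported in $B_{R/2}\cup B_{R/2}(x)$ with $\N_2(v)\le\ell^{2\theta}$. If $u,v\in\mathcal V$ and $\|u\|\le\ell^{\theta-1}$, then
\be\label{Q1}
W(v+u)=W(v)+\ell^2(u,\rho v)+\tfrac12\ell^2(u,\rho u)+O(\ell^{-\nu/2}).
\ee
On a typical event, the field $\vp=\phi+\ell\zeta$ satisfies, for all $v\in\mathcal V$,
\be\label{Q2}
W(v+\ell^{-2}\vp)-W(\ell^{-2}\vp)=W(v)+(\rho v,\vp)+O(\ell^{-\nu/2}).
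\ee
\end{lem}

\begin{proof}
By (\ref{young}), $\N_p(u)\le C\ell^{\theta-\nu}$. So (\ref{Q1}) follows from Taylor's formula, (\ref{H}) and (\ref{rho}).

Both sides of (\ref{Q2}) change by $\ve(v,\one)$ when $\ve\one$ is added to $\vp$. We may therefore take $\phi(0)=0$. By (\ref{subg}), $\phi(y)$ then has Gaussian tails with variance at most $C\log(2+|y|)$. Let $f$ be the restriction of $\ell^{-2}\vp$ to $\Omega=B_R\cup B_R(x)$. By the decay in (\ref{Cbd}), replacing $\ell^{-2}\vp$ by $f$ typically changes the left side of (\ref{Q2}) by a negligible amount.

We claim that typically
\be\label{Nf}
\N_r(f)\le\ell^{\theta-1}R^{2/r},\qquad r\in\{2,p\}.
\ee
For the part of $f$ coming from $\phi$ this is clear, since typically $|\phi|\le\log^2\ell$ on $\Omega$. For the part $f_1=\ell^{-1}1_\Omega\zeta$, use the decomposition preceding (\ref{young}). The fields $\na Gf_1$ and $\ell^{-1}Gf_1$ are Gaussian. Their pointwise variances are at most $C\ell^{-2}\log\ell$, and the sum of these variances is at most $CR^2\ell^{-2}\log\ell$. By Minkowski's inequality, the $k$th moment of their $\ell^r$ norms is at most $(C_k\ell^{-1}R^{2/r}\sqrt{\log\ell})^k$ for every $k$. This proves (\ref{Nf}).

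Thus $\N_2(f)\le\ell^{2\theta}$ and $\N_p(f)\le\ell^{2\theta-\nu}$. Finally,
\[
W(v+f)-W(f)-W(v)=\int_0^1\!\!\int_0^1(v,C_\ell(sv+s'f)f)\,ds\,ds' .
\]
By (\ref{H}) and (\ref{rho}) this equals $\ell^2(\rho v,f)+O(\ell^{6\theta-\nu})$. Since $\rho v$ is supported in $\Omega$, we have $\ell^2(\rho v,f)=(\rho v,\vp)$.
\end{proof}

By passing to a subsequence of the sequence defining $P$, we may assume that $a_\ell$ has a limit $a_\ell^\infty$ as $N\to\infty$, for each large $\ell$ which is a power of two.

\begin{proposition}\label{real}
The matrices $a_\ell^\infty$ converge to a matrix $a$ as $\ell\to\infty$. Put $g_0=1/(2\pi\sqrt{\det a})$. There are $\kappa>0$ and a function $\gamma$ on $\R$ such that, locally uniformly in real $\mu$,
\[
\log\langle e^{\mu\ve Y_x}\rangle=g_0\mu^2\log|x|_a+\gamma(\mu)+O(|x|^{-\kappa}).
\]
\end{proposition}

\begin{proof}
Let $v\in\mathcal V$ satisfy $(v,\one)=0$ and $(v,\Del^{-1}v)\le C\log\ell$. Conditioning on $\vp$ shows that $e^{\Gamma(v)}$ is the expectation of the exponential of the left side of (\ref{Q2}). By (\ref{subg}), (\ref{Cbd}) and (\ref{rho}), the exponentials of the left side and of $W(v)+(\rho v,\vp)$ have second moments at most $\ell^C$. Their first moments are at least $\ell^{-C}$. The exceptional event in Lemma \ref{quad} can therefore be discarded. Integrating out the noise in $(\rho v,\vp)$, we get
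\be\label{rec}
\Gamma(v)=W(v)+\tfrac12\ell^2\|\rho v\|^2+\Gamma(\rho v)+O(\ell^{-\nu/2}).
\ee

Now take $v=\mu(\del_0-\del_x)$, with $x$ in the annulus
\be\label{ann}
\ell^{1+\theta/16}\le|x|\le\ell^{1+\theta/8},
\ee
and let $n=\lceil\ell^{\theta/2}\rceil$. For $j\le n$ the function $\rho^jv$ is supported in $B_{R/2}$, so (\ref{rec}) applies to it. For $j\ge1$ we have $\|\rho^jv\|\le C/\ell$ by (\ref{rho}), and (\ref{Q1}) gives $W(\rho^jv)=\frac12\ell^2(v,\rho^{2j+1}v)+O(\ell^{-\nu/2})$. By (\ref{subg}) and (\ref{rho}),
\[
0\le\Gamma(\rho^nv)\le C|x|^2/(n\ell^2)\le C\ell^{-\theta/4}.
\]
Iterating (\ref{rec}) $n$ times, we obtain
\be\label{sum}
\Gamma(v)=W(v)+\mu^2\ell^2\sum_{j=2}^{2n}\big[\rho^j(0)-\rho^j(x)\big]+O(\ell^{-\theta/4}),
\ee
where $\rho^j(\cdot)$ is the convolution kernel of $\rho^j$.

By (\ref{Cbd}), $W(v)$ differs negligibly from $W(\mu\del_0)+W(-\mu\del_x)$. By (\ref{P2}) and the translation invariance of $\bar U_\ell$, we have $W(-\mu\del_x)=W(-\mu\del_0)+O(\ell^{-100})$. For $j\le j_0=\lfloor\ell^{\theta/32}\rfloor$ we have $\rho^j(x)=0$. So up to small errors, all dependence on $x$ in (\ref{sum}) comes from the terms with $j>j_0$. For these, (\ref{symb}) and (\ref{rho}) give
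\[
|\hat\rho(k)^j-e^{-j\ell^2k\cdot a_\ell k}|\le Cj\ell^4(\log\ell)^{44}|k|^4(1+c\ell^2|k|^2)^{1-j}.
\]
Fourier inversion then yields, with $y=|x|_{a_\ell}^2/4\ell^2$,
\[
\ell^2[\rho^j(0)-\rho^j(x)]=\frac{1-e^{-y/j}}{4\pi j\sqrt{\det a_\ell}}+O\big(j^{-2}(\log\ell)^{44}\big).
\]
Comparison with an integral shows that $\sum_{j_0<j\le2n}(1-e^{-y/j})/j$ equals $\log(y/j_0)$ plus Euler's constant, with an error $O(1/j_0+y/n)$.

Let $N\to\infty$, and put $q_\ell(x)=(2\pi\sqrt{\det a_\ell^\infty})^{-1}\log|x|_{a_\ell^\infty}$. We have shown that
\be\label{osc}
\log\langle e^{\mu\ve Y_x}\rangle-\mu^2q_\ell(x)\quad\text{has oscillation }O(\ell^{-\theta/40})\text{ on the annulus (\ref{ann}).}
\ee
Take $\mu=1$. On the wide overlap of the annuli for $\ell$ and $2\ell$, the function $q_\ell-q_{2\ell}$ has oscillation $O(\ell^{-\theta/40})$. Comparing $x$ with $2x$ shows that $a_\ell^\infty$ and $a_{2\ell}^\infty$ have the same determinant up to this error. Comparing different directions then shows that $|a_\ell^\infty-a_{2\ell}^\infty|\le C\ell^{-\theta/40}\log\ell$. Hence $a_\ell^\infty=a+O(\ell^{-\theta/50})$ for some $a$.

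We may now replace $q_\ell(x)$ in (\ref{osc}) by $g_0\log|x|_a$, at the cost of weakening the error to $O(\ell^{-\theta/60})$. Consecutive annuli overlap and these errors are summable over dyadic $\ell$. The proposition follows.
\end{proof}

\section{Complex Exponents}

It remains to bound the generating function off the real axis. We shall use the two constants theorem in the following form. Let $F$ be holomorphic on a closed rectangle which is symmetric about the real axis, with $|F|\le M$ there and $|F|\le\del\le M$ at the real points. On each compact subset of the interior we then have
\be\label{two}
|F|\le\del^\varpi M^{1-\varpi},
\ee
where $\varpi>0$ depends only on the two sets.

\begin{proposition}\label{upper}
For every $\eta>0$, uniformly for $|q|\le\pi/\ve$ and $s$ in bounded subsets of $\R$,
\[
|\langle e^{(s+iq)\ve Y_x}\rangle|\le C_\eta|x|^{-g_0q^2+\eta}\,\langle e^{s\ve Y_x}\rangle .
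\]
\end{proposition}

\begin{proof}
We work on the torus, with $N$ large along our subsequence. Put $Y=\phi(0)-\phi(x)$ and $v=s(\del_0-\del_x)$. Let $\E_s$ be expectation under the probability measure proportional to $e^{sY}P_N$, together with the noise. Define
\[
Z_\ell(\vp)=\E_s[e^{iqY}\mid\phi+\ell\zeta=\vp].
\]
This is the characteristic function of $Y$ under $P_{\ell,v+\ell^{-2}\vp}$, and $|Z_\ell|\le1$.

Fix small $\eta>0$, and then $\vartheta>0$ with $\vartheta\le\min(\eta,\theta/4)$ and $\vartheta g_0\pi^2/\ve^2\le\nu/4$. Let $\ell$ and $\ell'$ be powers of two, with $|x|^\eta\le\ell\le|x|^{1-2\eta}$ and with $L=\ell'/\ell$ between $\ell^\vartheta/2$ and $\ell^\vartheta$. We claim that for large $|x|$,
\be\label{step}
\E_s|Z_{\ell'}|\le CL^{-g_0q^2/(1+2\eta)}\,\E_s|Z_\ell|+\text{negligible}.
\ee
A bounded number of such steps leads from a scale near $|x|^\eta$ to a scale above $|x|^{1-2\eta}$. Since $|\E_se^{iqY}|\le\E_s|Z_{\ell'}|$ and $\eta$ is arbitrary, (\ref{step}) implies the proposition. Note that typical events remain typical under $\E_s$, by (\ref{subg}) and the Schwarz inequality.

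\emph{Step 1: two test functions.} Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\int\chi'^2\le1+\eta$. Put $r_1=\ell e^{\sqrt{\log\ell}}$ and
\[
b_1(y)=\chi\Big(\frac{\log(\ell'/|y|_a)}{\log(\ell'/r_1)}\Big),\qquad b_2(y)=b_1(y-x).
\]
Let $t=\ell'^2-\ell^2$ and $\mathcal E=(b_1,(K+t^{-1})b_1)$. We have $\|\Del b_1\|^2\le Cr_1^{-2}$ and $t^{-1}\|b_1\|^2\le C/\log^2L$. By (\ref{symb}) and the convergence of $a_\ell$ to $a$, it follows that
\be\label{energy}
\mathcal E=\frac{\int\chi'^2+o(1)}{g_0\log L},\qquad\text{so that}\quad\frac1{\mathcal E}\ge\frac{g_0\log L}{1+2\eta}.
\ee
The supports of $b_1$ and $b_2$ are much farther apart than the range of $K$. For $\tau\in\R^2$ write $\tau b=\tau_1b_1+\tau_2b_2$.

\emph{Step 2: local periodicity.} Uniformly in $\vp$,
\be\label{qp}
Z_\ell(\vp+\ve b_1)=e^{iq\ve}Z_\ell(\vp)+\text{negligible},\qquad Z_\ell(\vp+\ve b_2)=e^{-iq\ve}Z_\ell(\vp)+\text{negligible}.
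\ee
To prove this, note that $W'(f+\ve\ell^{-2}\one)=W'(f)+\ve\one$ for all $f$. The function $b_1$ agrees with $\one$ on $B_{cr_1}$ and vanishes on $B_{cr_1}(x)$. So by (\ref{Cbd}), replacing $f$ by $f_1=f+\ve\ell^{-2}b_1$ increases the mean of $Y$ under $P_{\ell,f}$ by $\ve$, up to a negligible error which is uniform in $f$. Apply this to $f+z(\del_0-\del_x)$ and integrate in real $z$. If $m$ is the mean of $Y$ under $P_{\ell,f}$, we find that the entire function
\[
z\mapsto\int e^{z(Y-m-\ve)}dP_{\ell,f_1}-\int e^{z(Y-m)}dP_{\ell,f}
\]
is negligible on bounded real intervals. It is at most $\ell^C$ on bounded complex sets, since by (\ref{Cbd}) the variance of $Y$ is at most $C\log\ell$ for every external field. By (\ref{two}) it is negligible at $z=iq$. The argument for $b_2$ is the same.

\emph{Step 3: integration over a plane.} Let $\vp=\phi+\ell\zeta$, and let $\vp'$ be obtained from $\vp$ by adding independent white noise of variance $t$. Then $Z_{\ell'}(\vp')=\E_s[Z_\ell(\vp)\mid\vp']$. The pair $(\vp,\vp')$ has density proportional to $e^{-\Phi}$, where
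\[
\Phi=\frac{\|\vp\|^2}{2\ell^2}-W(v+\ell^{-2}\vp)+\frac{\|\vp-\vp'\|^2}{2t}.
\]
This function is convex in $\vp$, by (\ref{P3}) and (\ref{rows}). Let $\Pi$ denote conditional expectation given $\vp'$ and given $\vp$ modulo the span of $b_1,b_2$. It averages over the points $\vp+\tau b$ with weight $e^{-\Phi(\vp+\tau b)}$.

Put $T=\ell^{\theta/2}$. For $|\tau|\le T$ the function $u=\ell^{-2}\tau b$ has $\|u\|\le\ell^{\theta-1}$. Apply (\ref{Q2}) to $v$ and $v+u$, and then apply (\ref{Q1}). On a typical event this gives
\be\label{plane}
\Phi(\vp+\tau b)-\Phi(\vp)=J\cdot\tau+\tfrac12\mathcal E|\tau|^2+O(\ell^{-\nu/2}),\qquad|\tau|\le T,
\ee
where $J_i=(Kb_i,\vp)-(b_i,\rho v)+t^{-1}(b_i,\vp-\vp')$. The middle term of $J_i$ has modulus $|s|$. Under the untilted measure the other two have Gaussian tails with variance at most $C\mathcal E$, by (\ref{subg}) and $K(\Del^{-1}+\ell^2)\le C$. So typically $|J|\le\log\ell$.

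On this event, (\ref{plane}) and convexity show that the region $|\tau|>T$ carries negligible conditional probability. On $|\tau|\le T$ the conditional density is $1+O(\ell^{-\nu/2})$ times a Gaussian density $\mathfrak g$. This density has covariance $\mathcal E^{-1}I$, and its center is within $C\log^2\ell$ of the origin. By (\ref{qp}), on the same region,
\[
Z_\ell(\vp+\tau b)=e^{iq(\tau_1-\tau_2)}z(\tau)+\text{negligible},
\]
where $z$ is periodic under $\ve\Z^2$ and $|z|\le1$. Let $\bar z$ be the average of $|z|$ over a period. Every Fourier coefficient of $z$ has modulus at most $\bar z$. Since $|q|\le\pi/\ve$, we get
\[
\Big|\int e^{iq(\tau_1-\tau_2)}z(\tau)\mathfrak g(\tau)\,d\tau\Big|\le\bar z\,\Big(\sum_{k\in\Z}e^{-(q+2\pi k/\ve)^2/2\mathcal E}\Big)^2\le C\bar z\,e^{-q^2/\mathcal E}.
\]
In the same way $\int|z|\mathfrak g=\bar z(1+o(1))$. Therefore, typically,
\[
|\Pi Z_\ell|\le C\big(e^{-q^2/\mathcal E}+\ell^{-\nu/2}\big)\,\Pi|Z_\ell|+\text{negligible}.
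\]
Now $\E_s|Z_{\ell'}|\le\E_s|\Pi Z_\ell|$. Together with (\ref{energy}) and the choice of $\vartheta$, this proves (\ref{step}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the entire functions $F_x(\mu)=|x|_a^{-g\mu^2}\langle e^{\mu Y_x}\rangle$, where $g=g_0/\beta$. Apply Propositions \ref{real} and \ref{upper} with $\mu/\ve$ as the exponent. On the real axis $F_x$ converges to a positive function $c$, locally uniformly, with error $O(|x|^{-\kappa})$. For all $\eta,D>0$,
\be\label{apriori}
|F_x(\mu)|\le C|x|^\eta,\qquad|\operatorname{Re}\mu|\le D,\quad|\operatorname{Im}\mu|\le\pi .
\ee
Let $|x|\le|x'|\le2|x|$ and apply (\ref{two}) to $F_x-F_{x'}$. On a compact subset of the open strip we obtain $|F_x-F_{x'}|\le C|x|^{\eta-\kappa\varpi}$. Choose $\eta=\kappa\varpi/2$ and sum over dyadic scales. It follows that $F_x$ converges on the compact set, with error $O(|x|^{-\kappa\varpi/2})$. The limit is a holomorphic extension of $c$.
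\end{proof}

\begin{proof}[Proof of Theorem \ref{cor}]
The function $c$ has no zeros in a complex neighborhood of a given real interval. So (\ref{cum}) follows from (\ref{FH}) and Cauchy's estimates. For (\ref{llt}), put $s=y/\sigma_x^2$, which stays bounded. Fourier inversion gives
\[
P(Y_x=y)=\frac1{2\pi}\int_{-\pi}^\pi\langle e^{(s+iq)(Y_x-y)}\rangle\,dq=\frac{e^{-y^2/2\sigma_x^2}}{2\pi}\int_{-\pi}^\pi e^{-\sigma_x^2q^2/2}F_x(s+iq)\,dq .
\]
By (\ref{apriori}), the part of the last integral with $|q|\ge\pi/2$ is bounded by a negative power of $|x|$. On the remaining part, $F_x(s+iq)=c(s)+iqc'(s)+O(q^2+|x|^{-\alpha})$. The odd term integrates to zero, and (\ref{llt}) follows.
\end{proof}

\end{document}
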